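\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Db}{\overline{D}}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\title{Is a H\"older continuous proper map\\ from $\B^n$ to $\B^{n+1}$ rational?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\centerline{\textbf{Abstract}}
We construct proper holomorphic maps from the ball of $\C^n$ to the ball of $\C^{n+1}$ which are H\"older continuous up to the boundary and are not rational. The source can be any strictly pseudoconvex domain, and the exponent depends only on $n$. The construction rests on a uniform lower bound for sums of peak functions with values in $n$-dimensional spaces, which we obtain from H\"ormander's $L^2$-estimates and the Lov\'asz local lemma.

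\section*{Introduction}

Proper holomorphic maps between balls are rigid as long as they are regular at the boundary. Denote by $\B^n$ the unit ball of $\C^n$, where $n\geq 2$. Herbert Alexander \cite{Alexander} proved that a proper self-map of $\B^n$ is an automorphism. Sidney Webster \cite{Webster} then showed that for $n\geq 3$, a proper map $\B^n\to\B^{n+1}$ of class $C^3$ on the closed ball is linear up to automorphisms. After the works of Joseph Cima and Ted Suffridge \cite{CS} and of James Faran \cite{Faran}, Xiaojun Huang \cite{Huang} reached the same conclusion for maps $\B^n\to\B^N$ of class $C^2$ whenever $N\leq 2n-2$. In any codimension, Franc Forstneri\v{c} \cite{F89} proved that proper maps of class $C^{N-n+1}$ are rational.

Continuous maps behave in the opposite way. Erik L\o w \cite{Low} and Forstneri\v{c} \cite{F86} mapped strictly pseudoconvex domains properly into balls of large dimension, and L\o w's maps can be taken continuous up to the boundary. Avner Dor \cite{Dor} and Monique Hakim \cite{Hakim} then obtained non-rational proper maps $\B^n\to\B^{n+1}$ which are continuous on the closed ball. Locating the passage from flexibility to rigidity is an old problem, see the survey \cite{Fsurvey}.

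Does H\"older continuity already lie on the rigid side? In large codimension it does not: for every $\alpha<1/6$, Berit Stens\o nes \cite{Stensones} found a dimension $N(n,\alpha)$ and a proper map $\B^n\to\B^{N(n,\alpha)}$ of class $C^\alpha$ which does not extend holomorphically across the sphere. On the other hand, rigidity holds above the exponent $1/2$ for maps with many symmetries \cite{HPSSWZ}. To our knowledge, the question has remained open in codimension one, and in the whole range $N\leq 2n-2$ of the linearity theorems. We answer it as follows, see Theorems \ref{theo convex} and \ref{theo target} and Corollary \ref{cor ball}.

\begin{theorem}\label{theo main}
For every $n\geq 2$, there exists $\alpha_n\in(0,\frac14]$ with the following property. Let $D\subset\C^n$ be a bounded strictly pseudoconvex domain with boundary of class $C^2$ and let $0<\alpha\leq\alpha_n$. Then there exists a proper holomorphic map $F:D\to\B^{n+1}$ which is $\alpha$-H\"older continuous on $\Db$ and satisfies
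$$1-|F(z)|\asymp \dist(z,\partial D)^{2\alpha}.$$
In particular, there exist non-rational proper holomorphic maps $\B^n\to\B^{n+1}$ which are H\"older continuous on the closed ball.
\end{theorem}

Here $\asymp$ means that the quotient of the two sides stays between positive constants. The dimension $n+1$ is optimal by Alexander's theorem. No such statement holds for maps smooth up to the boundary, since most strictly pseudoconvex domains with real analytic boundary have no such proper map to any ball \cite{F86}.

As in \cite{Low}, \cite{F86}, \cite{Dor} and \cite{Hakim}, we push the boundary values towards the sphere by adding sums of peak functions whose coefficients are orthogonal to the current map. To get a H\"older limit, we arrange that every step reduces the maximum of $1-|F|^2$ on $\partial D$ by a fixed factor, while the width of the peaks is only divided by a fixed factor. A similar balance between amplitudes and frequencies governs the H\"older versions of Nash's isometric embedding theorem, see \cite{CDS}.

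In codimension one the coefficients range over spaces of complex dimension $n$. We thus need a sum of peak functions with such coefficients which is bounded from below on all of $\partial D$, uniformly in the width of the peaks, see Theorem \ref{theo nonvanishing}. We draw the coefficients at random. The sum is then smaller than $\theta$ at a given point with probability $O(\theta^{2n})$, whereas $O(\theta^{1-2n})$ points per peak suffice to control it with precision $\theta$. The remaining factor $\theta$ allows us to apply the Lov\'asz local lemma.

Theorem \ref{theo nonvanishing} is related to the families of homogeneous polynomials without common zeros of Aleksandrov \cite{Aleksandrov}. It is also related to the quantitative transversality of Donaldson \cite{Donaldson} and Auroux \cite{Auroux}, where a dimension count is likewise turned into a uniform estimate for sums of peak sections. We do not use these results.

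The first section describes the boundary of $D$ at small scales, with constants depending only on the dimension. The second one constructs the peak functions and proves Theorem \ref{theo nonvanishing}. In the third one, we state our results on proper maps in full, carry out the iteration and list what remains open.

\tableofcontents

\section{Levi polynomials and geometry of the boundary}

This section introduces a non-isotropic distance to boundary points and estimates the covering numbers of its balls.

Throughout the paper, $n\geq2$ and $D\subset\C^n$ is a bounded strictly pseudoconvex domain with boundary $S$ of class $C^2$. We write $D=\{\rho<0\}$, where $\rho$ is a strictly plurisubharmonic function of class $C^2$ on a neighborhood $U$ of $\Db$ and $d\rho\neq0$ on $S$. The letter $C$ denotes positive constants which depend \emph{only on $n$}, and $C_D$ denotes positive constants which may depend on $D$ and $\rho$. Both may change from line to line. A scale $s>0$ is said to be \emph{small} when it lies below a threshold depending only on $D$ and $\rho$.

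\subsection{The boundary gauge}

For $a\in S$ and $\xi,\xi'\in\C^n$, set
$$H_a(\xi,\xi')=\sum_{i,j}\frac{\partial^2\rho}{\partial z_i\partial\bar z_j}(a)\,\xi_i\overline{\xi'_j},\qquad
Q_a(\xi,\xi')=\sum_{i,j}\frac{\partial^2\rho}{\partial z_i\partial z_j}(a)\,\xi_i\xi'_j.$$
The norms $|\xi|_a=H_a(\xi,\xi)^{1/2}$ are equivalent to the Euclidean norm $|\xi|$, up to a factor $C_D$. The Levi polynomial at $a$ is
$$P_a(z)=-2\,\partial\rho_a(z-a)-Q_a(z-a,z-a).$$

\begin{lemma}\label{lemma Levi}
There exists $\eps_0>0$ such that whenever $a,w\in S$ and $z\in\C^n$ are at mutual Euclidean distances at most $\eps_0$, the point $z$ lies in $U$, the norms satisfy $|\cdot|_w\leq2|\cdot|_a$, and
\begin{gather}
\tfrac12|z-a|_a^2\leq \re P_a(z)+\rho(z)\leq 2|z-a|_a^2,\label{Levi}\\
|P_a(z)-P_a(w)-P_w(z)|\leq 3|z-w|_w\big(|w-a|_w+|z-w|_w\big).\label{cocycle}
\end{gather}
\end{lemma}

\begin{proof}
The second derivatives of $\rho$ are uniformly continuous near $S$. This gives the comparison of the norms, and also (\ref{Levi}) by Taylor's formula. Set $\xi=z-w$ and $\xi'=w-a$. Then
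$$P_a(z)-P_a(w)-P_w(z)=2(\partial\rho_w-\partial\rho_a)(\xi)-2Q_a(\xi,\xi')+(Q_w-Q_a)(\xi,\xi).$$
Moreover $(\partial\rho_w-\partial\rho_a)(\xi)=Q_a(\xi,\xi')+H_w(\xi,\xi')+o(|\xi||\xi'|)$, uniformly as $\eps_0\to0$. The expression thus equals $2H_w(\xi,\xi')+o(|\xi||\xi'|+|\xi|^2)$, and (\ref{cocycle}) follows.
\end{proof}

Fix $\si_0>0$ such that $|\xi|_a\geq4\si_0$ for all $a\in S$ and all $\xi$ with $|\xi|\geq\eps_0/8$.

\begin{definition}\label{def gauge}
For $z\in\Db$ and $a\in S$, the gauge $\si(z,a)$ equals $\min(|P_a(z)|^{1/2},\si_0)$ if $|z-a|\leq\eps_0$, and $\si_0$ otherwise. The depth of $z$ is $h(z)=\inf_{a\in S}\si(z,a)$.
\end{definition}

By (\ref{Levi}) and the choice of $\si_0$,
\begin{equation}\label{close}
\si(z,a)<\si_0\quad\Longrightarrow\quad |z-a|_a\leq\sqrt2\,\si(z,a)\ \text{ and }\ |z-a|<\eps_0/8 .
\end{equation}
In particular, $|z-a|\leq C_D\,\si(z,a)$ in all cases. From (\ref{Levi}) we also get $h(z)^2\geq\min(|\rho(z)|,\si_0^2)$. Taking for $a$ a closest boundary point gives $h(z)^2\leq C_D\dist(z,S)$. Hence
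\begin{equation}\label{depth}
h(z)^2\asymp\dist(z,S).
\end{equation}

\begin{lemma}\label{lemma triangle}
For all $a,b\in S$ and $z\in\Db$, we have $\si(a,b)\leq4\big(\si(z,a)+\si(z,b)\big)$.
\end{lemma}

\begin{proof}
Set $x=\si(z,a)$ and $y=\si(z,b)$. We may assume that both are less than $\si_0$. By (\ref{close}), Lemma \ref{lemma Levi} then applies to the three points, $|z-a|_a\leq\sqrt2x$ and $|a-b|_a\leq\sqrt2x+2\sqrt2y$. Inequality (\ref{cocycle}) yields
\begin{align*}
|P_b(a)|&\leq |P_b(z)|+|P_a(z)|+3|z-a|_a\big(|a-b|_a+|z-a|_a\big)\\
&\leq y^2+13x^2+12xy\leq16(x+y)^2.\qedhere
\end{align*}
\end{proof}

\subsection{Coverings and nets}

For $b\in S$ and $r>0$, set $B(b,r)=\{z\in S\mid\si(z,b)\leq r\}$. Inside such a ball, we compare points by means of
$$\ell_r(z,w)=\frac{|P_w(z)|}{r^2}+\frac{|z-w|_w}{r}.$$
The boundary has dimension $2n$ for the gauge $\si$, but only $2n-1$ for $\ell_r$, as the next lemma shows. This difference is what lets us reach codimension one.

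\begin{lemma}\label{lemma covering}
There exists $r_0\in(0,\si_0)$ with the following property. For all $b\in S$, $0<r\leq r_0$ and $0<\theta\leq1$, the ball $B(b,r)$ is a union of at most $C\theta^{1-2n}$ pieces such that $\ell_r(z,w)\leq\theta$ whenever $z$ and $w$ lie in the same piece.
\end{lemma}

\begin{proof}
Denote by $\pi$ the $H_b$-orthogonal projection onto the complex hyperplane $\ker\partial\rho_b$, which we equip with the norm $|\cdot|_b$. The map
$$\Pi:z\in B(b,r)\mapsto\Big(\frac{\pi(z-b)}{r},\frac{\im P_b(z)}{r^2}\Big)\in\ker\partial\rho_b\times\R$$
takes values in the ball of radius $2$ of a Euclidean space of dimension $2n-1$. It therefore suffices to prove that $\ell_r(z,w)\leq C|\Pi(z)-\Pi(w)|$ for all $z,w\in B(b,r)$.

Set $\xi=z-w$ and $\tau=|\im(P_b(z)-P_b(w))|$. By (\ref{close}), both $|\xi|_w$ and $|w-b|_w$ are at most $Cr$. By (\ref{Levi}) and (\ref{cocycle}), both $|\re P_w(z)|$ and $|P_b(z)-P_b(w)-P_w(z)|$ are then at most $Cr|\xi|_w$. Consequently,
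\begin{equation}\label{vertical}
|P_w(z)|+|P_b(z)-P_b(w)|\leq2\tau+Cr|\xi|_w.
\end{equation}
Now $|\xi-\pi(\xi)|\leq C_D|\partial\rho_b(\xi)|$, and
$$2\,\partial\rho_b(\xi)=P_b(w)-P_b(z)-Q_b(z+w-2b,\xi).$$
We deduce that $|\xi|_w\leq2|\pi(\xi)|_b+C_D(\tau+r|\xi|_w)$. Choose $r_0$ so that this last constant satisfies $C_Dr_0\leq\frac12$. Then $|\xi|_w\leq4|\pi(\xi)|_b+\tau/r$. Together with (\ref{vertical}), this gives $\ell_r(z,w)\leq C(|\pi(\xi)|_b/r+\tau/r^2)$, as required.
\end{proof}

\begin{definition}\label{def net}
A subset of $S$ is $s$-separated if any two distinct points $a,b$ of it satisfy $\max(\si(a,b),\si(b,a))>s$. An $s$-net is a maximal $s$-separated subset.
\end{definition}

If $\Lambda$ is an $s$-net, then the balls $B(a,s)$, $a\in\Lambda$, cover $S$ by maximality.

\begin{lemma}\label{lemma net}
Let $s$ be small, $\Lambda$ be an $s$-net and $z\in\Db$. Then $\Lambda$ is finite and
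\begin{equation}\label{count}
\#\{a\in\Lambda\mid\si(z,a)\leq Ts\}\leq CT^{4n}\qquad\text{for } 1\leq T\leq\frac{r_0}{8s}.
\end{equation}
Moreover, for every $T\geq0$,
\begin{equation}\label{sum}
\sum_{a\in\Lambda,\ \si(z,a)\geq Ts}\Big(1+\frac{\si(z,a)}{s}\Big)e^{-\si(z,a)/2s}\leq Ce^{-T/8}.
\end{equation}
\end{lemma}

\begin{proof}
Let $s\leq r\leq r_0$ and apply Lemma \ref{lemma covering} with $\theta=(s/r)^2$. The gauge is at most $s$ on every pair of points of a piece, so that a piece contains at most one point of $\Lambda$. Hence $\#(\Lambda\cap B(b,r))\leq C(r/s)^{4n}$. Finitely many balls of radius $r_0$ cover $S$, so that $\#\Lambda\leq C_Ds^{-4n}$. By Lemma \ref{lemma triangle}, the set counted in (\ref{count}) lies in the ball of radius $8Ts$ centered at any of its elements. This proves (\ref{count}).

Grouping the points of $\Lambda$ according to the integer part of $\si(z,a)/s$, we get
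$$\sum_{a\in\Lambda}e^{-\si(z,a)/8s}\leq C\sum_{m\geq1}m^{4n}e^{-(m-1)/8}+C_Ds^{-4n}e^{-r_0/64s}.$$
The right hand side is at most $C$ when $s$ is small. Inequality (\ref{sum}) follows, since $(1+x)e^{-x/2}\leq Ce^{-T/8}e^{-x/8}$ for $x\geq T$.
\end{proof}

\section{Random sums of peak functions without zeros}\label{section peak}

We attach a peak function to every point of a net and show that a suitable vector-valued combination of these functions stays away from zero on the whole boundary. Proper maps play no role in this section.

\subsection{Notations and result}

Denote by $A^1(D)$ the space of functions which are holomorphic on $D$ and of class $C^1$ on $\Db$.

\begin{proposition}\label{prop peak}
For every small $s$ and every $a\in S$, there exists $p_a\in A^1(D)$ such that for all $z\in\Db$ and $w\in S$:
\begin{enumerate}
\item[(a)] $|p_a(z)|\leq4e^{-\si(z,a)/2s}$ and $|dp_a(z)|\leq C_Ds^{-2}e^{-\si(z,a)/2s}$;
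\item[(b)] $|p_a(z)|\geq\frac12$ if $\si(z,a)\leq s$;
\item[(c)] $|p_a(z)-p_a(w)|\leq C\,\ell_s(z,w)\,e^{-\si(w,a)/2s}$ if $\si(z,w)\leq s$.
\end{enumerate}
\end{proposition}

We call $p_a$ the peak function of scale $s$ at $a$. Note that by (\ref{close}),
\begin{equation}\label{ell}
\si(z,w)\leq s\quad\Longrightarrow\quad\ell_s(z,w)\leq3\,\si(z,w)/s.
\end{equation}

\begin{theorem}\label{theo nonvanishing}
There exists $\eta\in(0,\frac12)$, depending only on $n$, with the following property. Let $s$ be small and $\Lambda$ be an $s$-net. Let $N$ be any integer and let $V_a\subset\C^N$, $a\in\Lambda$, be complex linear subspaces of dimension at least $n$. Then there exist vectors $v_a\in V_a$ of norm at most one such that the peak functions of scale $s$ satisfy
$$\forall z\in S,\qquad \eta\leq\Big|\sum_{a\in\Lambda}p_a(z)v_a\Big|\leq\frac12.$$
\end{theorem}

No relation between the spaces $V_a$ is assumed.

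\subsection{Peak functions}

\begin{proof}[Proof of Proposition \ref{prop peak}]
For $\re\zeta>-1$, set $\varphi(\zeta)=\exp(1-\sqrt{1+\zeta})$, with the principal square root. When $\re\zeta\geq0$, this root has argument in $[-\frac\pi4,\frac\pi4]$ and modulus at least $\max(1,|\zeta|^{1/2})$. Hence, on this half-plane,
\begin{equation}\label{phi}
|\varphi'(\zeta)|\leq|\varphi(\zeta)|\leq3e^{-|\zeta|^{1/2}/2},\qquad\text{and}\qquad|\varphi(\zeta)|\geq e^{1-\sqrt2}>0.6\ \text{ if }|\zeta|\leq1.
\end{equation}
Two such roots make an angle at most $\frac\pi2$, so that their sum is at least as long as each of them. Thus, for $\re\zeta,\re\zeta'\geq0$,
\begin{equation}\label{root}
\big|\sqrt{1+\zeta}-\sqrt{1+\zeta'}\big|\leq\frac{|\zeta-\zeta'|}{\max(1,|\zeta'|^{1/2})}.
\end{equation}

Fix a bounded pseudoconvex neighborhood $D'\Subset U$ of $\Db$ on which $\rho<\si_0^2$, and a neighborhood $D''\Subset D'$ of $\Db$. Fix also a smooth function $\chi:\C^n\to[0,1]$, equal to one on $\{|\xi|\leq\eps_0/2\}$ and supported in $\{|\xi|<\eps_0\}$. By (\ref{Levi}), $\re P_a\geq7\si_0^2$ on
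$$\Gamma=\{z\in D'\mid\eps_0/8\leq|z-a|\leq\eps_0\}.$$
By (\ref{phi}), the function $\varphi(P_a/s^2)$ and its differential are bounded on $\Gamma$ by $C_Ds^{-2}e^{-\sqrt7\si_0/2s}$, which is $o(e^{-\si_0/s})$. The form
$$\beta=\varphi(P_a(z)/s^2)\,\bar\partial\chi(z-a),$$
extended by zero outside $\Gamma$, is thus smooth and $\bar\partial$-closed on $D'$, and its $C^1$-norm is $o(e^{-\si_0/s})$.

By H\"ormander's theorem \cite{Hormander}, the equation $\bar\partial f=\beta$ has a solution on the bounded pseudoconvex set $D'$ with $\|f\|_{L^2}\leq C_D\|\beta\|_{L^2}$. The Laplacian of $f$ is a combination of first derivatives of $\beta$. By interior elliptic estimates, $f$ is smooth and $\|f\|_{C^1(D'')}=o(e^{-\si_0/s})$. All these estimates are uniform in $a$. We set
$$p_a(z)=\chi(z-a)\,\varphi(P_a(z)/s^2)-f(z).$$
This function belongs to $A^1(D)$, since $\re P_a(z)\geq0$ for $z\in\Db$ with $|z-a|\leq\eps_0$. Properties (a) and (b) follow from (\ref{phi}), (\ref{close}) and the bound $\si\leq\si_0$.

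Assume now that $\si(z,w)\leq s$ and write $\ell=\ell_s(z,w)$, so that $\ell\leq3$. We have $|z-w|\leq C_Ds\ell$. For small $s$, the segment $[w,z]$ therefore lies in $D''$ and has length at most $\min(\ell,\eps_0/8)$.

If $|w-a|>\eps_0/4$, this segment avoids the ball of radius $\eps_0/8$ around $a$. The formula defining $p_a$ then makes sense along it and gives $|dp_a|\leq e^{-\si_0/s}$, which proves (c) in this case.

If $|w-a|\leq\eps_0/4$, the cut-off equals one at $z$ and $w$, and $|f(z)-f(w)|\leq\ell e^{-\si_0/s}$. Set $\zeta=P_a(z)/s^2$ and $\zeta'=P_a(w)/s^2$. By Lemma \ref{lemma Levi}, $|w-a|_w\leq2\sqrt2\,s|\zeta'|^{1/2}$ and
$$|\zeta-\zeta'|\leq C\ell\max(1,|\zeta'|^{1/2}).$$
By (\ref{root}), the exponents in $\varphi(\zeta)$ and $\varphi(\zeta')$ differ by at most $C\ell$. Since $\ell\leq 3$, we get $|\varphi(\zeta)-\varphi(\zeta')|\leq C\ell|\varphi(\zeta')|$, and (c) follows from (\ref{phi}).
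\end{proof}

\subsection{Proof of Theorem \ref{theo nonvanishing}}

We use the local lemma of Erd\H{o}s and Lov\'asz \cite{EL} in the following form, see \cite[Corollary 5.1.2]{AS}.

\begin{theorem}\label{theo LLL}
Consider finitely many events, each determined by a subset of a family of independent random variables. Assume that every event has probability at most $p$ and shares a variable with at most $\Delta$ other events. If $ep(\Delta+1)\leq1$, then with positive probability none of the events occurs.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theo nonvanishing}]
Passing to subspaces, we may assume that every $V_a$ has dimension $n$. Draw the vectors $v_a$ independently, each one uniformly in the unit ball of $V_a$. For $z\in S$ and $T\geq1$, set
$$G(z)=\sum_{a\in\Lambda}p_a(z)v_a,\qquad G_T(z)=\sum_{a\in\Lambda,\ \si(z,a)\leq Ts}p_a(z)v_a.$$
By Proposition \ref{prop peak} and (\ref{sum}), there exists $K\geq1$, depending only on $n$, such that for every outcome and all $z,w\in S$ with $\si(z,w)\leq s$,
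\begin{equation}\label{K}
\begin{gathered}
|G(w)|\leq K,\qquad|G(w)-G_T(w)|\leq Ke^{-T/8},\\
|G(z)-G(w)|\leq K\ell_s(z,w).
\end{gathered}
\end{equation}

Let $\theta\in(0,\frac12)$ be a number depending only on $n$, to be chosen below, and set $T=8\log(1/\theta)$. Since $s$ is small, we may assume that $32(T+1)s\leq r_0$. For every $b\in\Lambda$, cut $B(b,s)$ into pieces by Lemma \ref{lemma covering} and pick a point in each piece. We get a set $W_b$ of at most $C\theta^{1-2n}$ points. For $w\in\bigcup_bW_b$, consider the event
$$E_w=\{|G_T(w)|\leq3K\theta\}.$$

Let $w\in W_b$. The vector $v_b$ appears in $G_T(w)$ with a coefficient of modulus at least $\frac12$. Once the other vectors are fixed, $E_w$ thus confines $v_b$ to a ball of radius $6K\theta$ in $V_b$. This space has real dimension $2n$, so that
$$\mathbb P(E_w)\leq(6K\theta)^{2n}.$$

By (\ref{count}), $E_w$ is determined by at most $CT^{4n}$ of the vectors. Conversely, if $v_a$ appears in $G_T(w')$ for some $w'\in W_{b'}$, then $\si(a,b')\leq4(T+1)s$ by Lemma \ref{lemma triangle}. For a given $a$, this leaves at most $CT^{4n}$ choices of $b'$, again by (\ref{count}). Every event therefore shares a variable with at most $CT^{8n}\theta^{1-2n}$ others. With the notations of Theorem \ref{theo LLL},
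$$ep(\Delta+1)\leq C\,\theta\,\big(\log(1/\theta)\big)^{8n},$$
where $C$ does not depend on $\theta$. We choose $\theta$ so that this is at most one, and fix an outcome for which no $E_w$ occurs.

Every $z\in S$ lies in a piece of some ball $B(b,s)$. The point $w$ picked in this piece satisfies $\ell_s(z,w)\leq\theta$, and in particular $\si(z,w)\leq s$. By (\ref{K}),
$$K\geq|G(z)|\geq3K\theta-K\theta-K\theta=K\theta.$$
Dividing all the vectors by $2K$ gives the result, with $\eta=\theta/2$.
\end{proof}

\section{H\"older proper maps in codimension one}

\subsection{Statement of the results}

The construction only uses the convexity of a defining function of the target.

\begin{definition}\label{def admissible}
A function $\psi:\C^N\to\R$ of class $C^2$ is admissible if its real Hessian satisfies $|\xi|^2\leq d^2\psi(\xi,\xi)\leq3|\xi|^2$ everywhere. The defect of a map $F:\Db\to\C^N$ is then the function $-\psi\circ F$.
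\end{definition}

The main example is $\psi(w)=|w|^2-1$.

\begin{theorem}\label{theo convex}
There exists $\alpha_n\in(0,\frac14]$, depending only on $n$, with the following property. Let $0<\alpha\leq\alpha_n$, $N>n$ and $\psi$ be an admissible function on $\C^N$. Let $F_0\in A^1(D)^N$ have positive defect $u_0$ on $\Db$. Then $F_0$ can be approximated, uniformly on compact subsets of $D$, by proper holomorphic maps $F:D\to\{\psi<0\}$ which are $\alpha$-H\"older continuous on $\Db$ and satisfy
$$-\psi(F(z))\asymp\dist(z,S)^{2\alpha}\qquad\text{and}\qquad\sup_{\Db}|F-F_0|\leq C\big(\max_Su_0\big)^{1/2}.$$
\end{theorem}

\begin{corollary}\label{cor ball}
Let $N>n\geq2$ and $0<\alpha\leq\alpha_n$. Every holomorphic map $\B^n\to\B^N$ is a locally uniform limit of proper holomorphic maps which are $\alpha$-H\"older continuous on the closed ball and satisfy no H\"older condition of larger exponent near any boundary point. These maps are not rational.
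\end{corollary}

The same exponents work for arbitrary smoothly bounded targets.

\begin{theorem}\label{theo target}
Let $N>n$, $0<\alpha\leq\alpha_n$ and $\Omega\subset\C^N$ be a bounded domain with boundary of class $C^2$. Then there exists a proper holomorphic map $F:D\to\Omega$ which is $\alpha$-H\"older continuous on $\Db$ and satisfies $\dist(F(z),\partial\Omega)\asymp\dist(z,S)^{2\alpha}$.
\end{theorem}

Theorem \ref{theo main} follows from Theorem \ref{theo convex}, applied to the ball $\B^{n+1}$ and $F_0=0$, together with Corollary \ref{cor ball}.

\subsection{Reduction of the defect}

For a scalar or vector-valued function $f$ on $\Db$, set
$$[f]=\sup\Big\{\frac{|f(z)-f(w)|}{\si(z,w)}\ \Big|\ z\in\Db,\ w\in S,\ z\neq w\Big\}.$$
This seminorm is finite when $f$ is of class $C^1$, since $|z-w|\leq C_D\,\si(z,w)$. Set also $\kappa=\eta^2/8$, where $\eta$ is given by Theorem \ref{theo nonvanishing}. The following proposition is the inductive step of the construction.

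\begin{proposition}\label{prop step}
There exists $M\geq1$, depending only on $n$, with the following property. Let $N>n$, $\psi$ be an admissible function on $\C^N$ and $F\in A^1(D)^N$ have defect $u$. Let $\delta>0$, $0<\eps\leq1$ and a small $s$ satisfy
\begin{equation}\label{hyp}
\max_Su\leq2\delta,\qquad s[F]\leq\eps\sqrt\delta,\qquad s[u]\leq\eps\delta.
\end{equation}
Then there exists $g\in A^1(D)^N$ such that, denoting by $\tilde u$ the defect of $F+g$:
\begin{enumerate}
\item[(i)] on $\Db$, we have $|dg|\leq C_D\sqrt\delta\,s^{-2}$ and
$$|g|\leq M\sqrt\delta\,e^{-h/8s},\qquad|\tilde u-u|\leq M\delta\,e^{-h/8s};$$
\item[(ii)] on $S$, we have $\min(u,\delta)-M\eps\delta\leq\tilde u\leq(2-4\kappa+M\eps)\delta$;
\item[(iii)] $s[g]\leq M\sqrt\delta$ and $s[\tilde u-u]\leq M\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Lambda$ be an $s$-net. For $a\in\Lambda$, the space $V_a=\ker\partial\psi_{F(a)}$ has dimension at least $N-1\geq n$. Let $v_a\in V_a$ be given by Theorem \ref{theo nonvanishing} and set $G=\sum_ap_av_a$. The function $t=\max(u/\delta-1,0)$ maps $S$ to $[0,1]$, and we define
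$$g=\sqrt\delta\sum_{a\in\Lambda}t(a)\,p_a\,v_a.$$
The real linear form $d\psi_{F(a)}$ vanishes on the complex line $\C v_a$, and $d\psi$ is $3$-Lipschitz. Hence, for all $z\in\Db$ and $\lambda\in\C$,
\begin{equation}\label{tangent}
|d\psi_{F(z)}(\lambda v_a)|\leq3|\lambda|\,|F(z)-F(a)|\leq3|\lambda|\,\eps\sqrt\delta\,\frac{\si(z,a)}{s}.
\end{equation}

\emph{Proof of (i).} We combine Proposition \ref{prop peak}(a) and (\ref{tangent}) with (\ref{sum}), taken at $T=h(z)/s$. This gives the bound on $dg$, as well as
\begin{equation}\label{first order}
|g|\leq C\sqrt\delta\,e^{-h/8s},\qquad|d\psi_F(g)|\leq C\eps\delta\,e^{-h/8s}.
\end{equation}
By Taylor's formula,
\begin{equation}\label{Taylor}
\tfrac12|g|^2\leq u-\tilde u-d\psi_F(g)\leq\tfrac32|g|^2.
\end{equation}
The bound on $\tilde u-u$ follows.

\emph{Proof of (ii).} For $z\in S$, we have $|t(z)-t(a)|\leq\eps\,\si(z,a)/s$ by (\ref{hyp}). By (\ref{sum}) again, $|g-\sqrt\delta\,tG|\leq C\eps\sqrt\delta$ on $S$. Thus $|g|^2$ differs from $\delta t^2|G|^2$ by at most $C\eps\delta$. Since $\eta\leq|G|\leq\frac12$, inequalities (\ref{first order}) and (\ref{Taylor}) give
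$$4\kappa t^2-C\eps\leq\frac{u-\tilde u}{\delta}\leq t^2+C\eps\qquad\text{on }S.$$
Now $u=\min(u,\delta)+t\delta$. The lower bound in (ii) follows from $t\geq t^2$. The upper bound follows from $1+t-4\kappa t^2\leq2-4\kappa$, which holds on $[0,1]$ because $8\kappa\leq1$.

\emph{Proof of (iii).} Let $z\in\Db$ and $w\in S$, and set $x=\si(z,w)/s$. We have to bound the increments of $g$ and $\tilde u-u$ between $w$ and $z$ by $C\sqrt\delta\,x$ and $C\delta x$ respectively. For $x\geq1$, this follows from (i). For $x\leq1$, Proposition \ref{prop peak}(c), together with (\ref{ell}), (\ref{sum}) and (\ref{tangent}) at the point $w$, gives
\begin{equation}\label{increments}
|g(z)-g(w)|\leq C\sqrt\delta\,x,\qquad\big|d\psi_{F(w)}\big(g(z)-g(w)\big)\big|\leq C\delta x.
\end{equation}
Set $F_\tau=F+\tau g$, so that $u-\tilde u=\int_0^1d\psi_{F_\tau}(g)\,d\tau$. The increment of the integrand equals
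\begin{align*}
&\big(d\psi_{F_\tau(z)}-d\psi_{F_\tau(w)}\big)\big(g(z)\big)+\big(d\psi_{F_\tau(w)}-d\psi_{F(w)}\big)\big(g(z)-g(w)\big)\\
&\qquad+d\psi_{F(w)}\big(g(z)-g(w)\big).
\end{align*}
We have $|F_\tau(z)-F_\tau(w)|\leq C\sqrt\delta\,x$ by (\ref{hyp}) and (\ref{increments}), and $|g|\leq C\sqrt\delta$. Each of the three terms is thus at most $C\delta x$.
\end{proof}

\subsection{Proof of the main results}

\subsubsection{Proof of Theorem \ref{theo convex}}

Set
$$q=1-\kappa,\qquad\eps=\frac{\kappa}{M},\qquad R_0=\frac{1+M}{\eps q},\qquad\alpha_n=\frac{\log(1/q)}{4\log R_0}.$$
These numbers depend only on $n$. Since $q\geq\frac12$ and $R_0\geq2$, we have $0<\alpha_n\leq\frac14$. Given $0<\alpha\leq\alpha_n$, define $R\geq R_0$ by $q=R^{-4\alpha}$. Finally, set $\delta_0=\frac12\max_Su_0$ and $\delta_j=q^j\delta_0$.

We construct maps $F_{j+1}=F_j+g_j$, of defects $u_{j+1}$, by applying Proposition \ref{prop step} to $F_j$ with parameters $\delta_j$, $\eps_j\leq\eps$ and $s_j$. By (ii),
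$$\max_Su_{j+1}\leq(2-3\kappa)\delta_j\leq2\delta_{j+1},$$
so that the first condition in (\ref{hyp}) holds at every step.

\emph{Preparation.} Let $m=\min_Su_0>0$ and choose $J\geq1$ such that $\delta_J<m$. The number
$$\gamma=\frac{\min(m,\delta_{J-1})-\delta_J}{J}$$
is positive. For $j<J$, choose $\eps_j\leq\eps$ with $M\eps_j\delta_j\leq\gamma$. Then choose a small $s_j$ for which (\ref{hyp}) holds, as it does for all $s_j$ close enough to zero. By (ii), $u_{j+1}\geq\min(u_j,\delta_j)-\gamma$ on $S$. After $J$ steps,
$$\min_Su_J\geq\min(m,\delta_{J-1})-J\gamma=\delta_J.$$

\emph{Iteration at geometric scales.} For $j\geq J$, we take $\eps_j=\eps$ and $s_j=R^{J-j}s_J$. We claim that if $s_J$ is close enough to zero, then for all $j\geq J$,
\begin{equation}\label{induction}
\delta_j\leq u_j\leq2\delta_j\ \text{ on }S,\qquad s_j[F_j]\leq\eps\sqrt{\delta_j},\qquad s_j[u_j]\leq\eps\delta_j.
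\end{equation}
For $j=J$, this follows from the preparation and the choice of $s_J$. If (\ref{induction}) holds for $j$, then Proposition \ref{prop step} applies. By (ii), $u_{j+1}\geq(1-\kappa)\delta_j=\delta_{j+1}$ on $S$. By (iii),
\begin{gather*}
s_{j+1}[F_{j+1}]\leq\frac{1+M}{R}\sqrt{\delta_j}\leq\eps q\sqrt{\delta_j}\leq\eps\sqrt{\delta_{j+1}},\\
s_{j+1}[u_{j+1}]\leq\frac{1+M}{R}\,\delta_j\leq\eps\delta_{j+1}.
\end{gather*}
This proves the claim.

\emph{Convergence and approximation.} By (i), the series $F=F_0+\sum_jg_j$ converges uniformly on $\Db$, and
$$\sup_{\Db}|F-F_0|\leq\frac{M\sqrt{\delta_0}}{1-\sqrt q}.$$
The map $F$ is thus holomorphic on $D$ and continuous on $\Db$. Its defect $u$ vanishes on $S$ by (\ref{induction}). On a compact subset of $D$, the depth is at least some $h_0>0$, and (i) improves the last bound by the factor $\sup_je^{-h_0/8s_j}$. The scales $s_0,\dots,s_J$ can be taken as close to zero as we wish, which gives the approximation.

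\emph{H\"older continuity.} In the rest of the proof, $C'$ denotes positive constants which do not depend on $j$ or on the points considered. By the choice of $R$, the quotient $\delta_j/s_j^{4\alpha}$ is constant for $j\geq J$. Since $S$ is of class $C^2$, any two points $z,z'\in\Db$ are joined in $\Db$ by a path of length at most $C_D|z-z'|$. By (i), for $j\geq J$,
$$|g_j(z)-g_j(z')|\leq C'\min\big(s_j^{2\alpha},\ s_j^{2\alpha-2}|z-z'|\big).$$
We use the first bound when $s_j^2\leq|z-z'|$ and the second one otherwise. Each of the two geometric series is at most $C'|z-z'|^\alpha$. As $F_J$ is Lipschitz, $F$ is $\alpha$-H\"older continuous on $\Db$.

\emph{Properness.} The function $-u_j=\psi\circ F_j$ is plurisubharmonic, since $\psi$ is convex. By the maximum principle and (\ref{induction}), $u_j\geq\delta_j$ on $\Db$ for $j\geq J$. By (i),
\begin{equation}\label{tail}
|u-u_j|\leq\sum_{i\geq j}M\delta_ie^{-h/8s_i}\leq\frac{M}{\kappa}\,\delta_j\,e^{-h/8s_j}.
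\end{equation}
Set $L=8\log(2M/\kappa)$. Given $z\in D$, let $j\geq J$ be the least index such that $Ls_j\leq h(z)$. If $j>J$, then $h(z)<LRs_j$, and if $j=J$, then $h(z)\leq\si_0$. In both cases $h(z)\leq C's_j$. By (\ref{tail}), $|u(z)-u_j(z)|\leq\delta_j/2$, so that $u(z)\geq\delta_j/2$. For the upper bound, choose $w\in S$ with $\si(z,w)\leq2h(z)$. By (\ref{induction}),
$$u(z)\leq u_j(w)+2h(z)[u_j]+\delta_j/2\leq C'\delta_j.$$
Using (\ref{depth}), we conclude that
$$u(z)\asymp\delta_j\asymp s_j^{4\alpha}\asymp h(z)^{4\alpha}\asymp\dist(z,S)^{2\alpha}.$$
In particular, the continuous map $F$ sends $D$ to $\{\psi<0\}$ and $S$ to $\{\psi=0\}$, so that it is proper.\qed

\subsubsection{Proof of Corollary \ref{cor ball}}

A holomorphic map $f:\B^n\to\B^N$ is the locally uniform limit of the maps $z\mapsto f(rz)$ as $r$ increases to one. Theorem \ref{theo convex} applies to each of them, with $\psi(w)=|w|^2-1$. Let $F$ be one of the resulting proper maps. Assume that it is $\alpha'$-H\"older continuous near some $w\in\partial\B^n$, with $\alpha'>\alpha$. We may suppose that $\alpha'<\frac12$.

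The map $\lambda\mapsto F(\lambda w)$ is holomorphic on the unit disc, continuous on its closure and of norm one on the circle. By the Poisson formula, for $0<r<1$,
$$1-|F(rw)|^2=\frac1{2\pi}\int_{-\pi}^{\pi}|F(e^{i\vartheta}w)-F(rw)|^2\,\frac{1-r^2}{|e^{i\vartheta}-r|^2}\,d\vartheta.$$
As $r\to1$, a fixed small interval around $\vartheta=0$ contributes $O((1-r)^{2\alpha'})$ and its complement contributes $O(1-r)$. This contradicts $1-|F(rw)|^2\asymp(1-r)^{2\alpha}$.

Finally, a rational map is holomorphic near every point of the sphere where its denominator does not vanish. Such points exist, so that $F$ is not rational.\qed

\subsubsection{Proof of Theorem \ref{theo target}}

A point of $\overline\Omega$ at maximal distance from the origin is a strictly pseudoconvex boundary point. Choose a strictly plurisubharmonic defining function of $\Omega$ near this point, and take a multiple of its Levi polynomial as last coordinate. After a linear choice of the other coordinates, we get a holomorphic chart in which the defining function reads
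$$c\,\re w_N+|w|^2+\varrho(w).$$
Here $c>0$, and $\varrho$ is of class $C^2$ and vanishes at the origin together with its first and second derivatives.

Let $\chi$ be a smooth compactly supported function on $\C^N$, equal to one on $\B^N$. The second derivatives of $\chi(w/\lambda)\varrho(w)$ tend uniformly to zero with $\lambda$. We can thus fix $\lambda>0$ such that the ball $\lambda\B^N$ lies in the chart and
$$\psi(w)=c\,\re w_N+|w|^2+\chi(w/\lambda)\varrho(w)$$
is admissible. This function defines $\Omega$ in $\lambda\B^N$.

Apply Theorem \ref{theo convex} to the constant map $F_0=(0,\dots,0,-\tau)$, whose defect is $c\tau+O(\tau^2)$. The resulting map satisfies $\sup_{\Db}|F|=O(\sqrt\tau)$. For $\tau>0$ close enough to zero, it takes values in $\frac\lambda2\B^N$. Its composition with the inverse of the chart has the required properties.\qed

\subsection{Final remarks}

1. Theorem \ref{theo main} shows that the supremum of the H\"older exponents of non-rational proper maps $\B^n\to\B^{n+1}$ is positive. We do not determine its value. Our exponent $\alpha_n$ is of order at most $\eta^2$ and is certainly far from optimal. We do not know whether the supremum stays bounded away from zero as $n$ grows.

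2. The hypothesis $N>n$ is used only once, to ensure that $\dim V_a\geq n$. For $N=n$, the probability $O(\theta^{2n})$ in the proof of Theorem \ref{theo nonvanishing} would become $O(\theta^{2n-2})$, which no longer compensates for the $\theta^{1-2n}$ test points. This agrees with Alexander's theorem.

3. The simpler peak functions $\exp(-P_a/s^2)$ would not suit our iteration. In the boundary direction transverse to the complex tangent space, they oscillate at scale $s^2$ but only decay at scale $s$. The square root in $\varphi$ makes these two scales agree, and this is why consecutive scales $s_j$ can have a fixed ratio.

\end{document}
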